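\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rm}{Remark}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\g{{\mathbf g}}
\def\bCP{\overline{{\mathbb C}{\mathbb P}}{}^{2}}
\def\Mod{\operatorname{Mod}}
\def\Diff{\operatorname{Diff}}
\def\id{\operatorname{id}}
\def\vin{v_{\rm in}}
\def\vout{v_{\rm out}}

\begin{document}

\title[Simply connected $4$-manifolds and the halting problem]
{Absolutely exotic simply connected $4$-manifolds and the halting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the diffeomorphism problem for compact simply connected smooth $4$-manifolds with boundary is undecidable. No algorithm can tell whether two framed links in $S^3$ have diffeomorphic traces, even if one link is fixed and the traces are known to be homeomorphic. Akbulut--Ruberman and Akbulut--Yildiz obtain absolutely exotic manifolds by removing the symmetries of the boundary. We keep an infinite group of symmetries, chosen so that its action on smooth structures runs a register machine.
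\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The \emph{trace} of a framed link in $S^3$ is the compact simply connected $4$-manifold obtained by attaching $2$-handles to $B^4$ along the link. Our main result is:

\begin{Thm}\label{T1}
There is a trace $X$ such that no algorithm can decide, given a framed link whose trace is homeomorphic to $X$, whether that trace is diffeomorphic to $X$. In particular, the diffeomorphism problem for compact simply connected smooth $4$-manifolds is undecidable.
\end{Thm}

Markov \cite{ma} proved that closed $4$-manifolds cannot be classified by an algorithm. In his argument and its refinements (see \cite{klr}), the undecidable question is one about fundamental groups. Without a fundamental group there are positive results. Closed simply connected smooth manifolds of dimension at least $5$ can be recognized among simply connected manifolds \cite{nw}, and so can closed simply connected topological $4$-manifolds \cite{b}. The boundary alone causes no trouble either, since closed oriented $3$-manifolds can be classified by an algorithm \cite{ku}. In Theorem~\ref{T1} every manifold is visibly simply connected, and only the smooth structure varies. The introduction of \cite{b} asks whether diffeomorphism of homeomorphic $4$-manifolds is decidable. For compact manifolds the answer is thus negative already in the simply connected case. Our manifolds have nonempty boundary, and we do not settle the closed simply connected case.

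Call a trace an \emph{exotic copy} of $X$ if it is homeomorphic but not diffeomorphic to $X$.

\begin{Thm}\label{T2}
The manifold $X$ of Theorem~\ref{T1} can be chosen with the following properties.
\begin{enumerate}
\item[(a)] Let $J_1,J_2,\dots$ be integer valued diffeomorphism invariants of traces, with $J_k$ computable from $k$ and a link diagram. Then $X$ has an exotic copy on which every $J_k$ takes the same value as on $X$.
\item[(b)] If ZFC is consistent, then $X$ has an exotic copy which cannot be proved in ZFC to be exotic.
\end{enumerate}
\end{Thm}

Both theorems are consequences of the next one.

\begin{Thm}\label{T3}
For every recursively enumerable set $S\subset\N$ there are a trace $X$ and a computable sequence of framed links, with traces $X_n$ all homeomorphic to $X$, such that $X_n$ is diffeomorphic to $X$ if and only if $n\in S$.
\end{Thm}

The starting point is the passage from relative to absolute exoticness. Akbulut and Ruberman \cite{ar} make this passage by attaching a cobordism which removes the unwanted symmetries of the boundary. Akbulut and Yildiz \cite{ay} carry it out for Stein manifolds, using concordances in $S^1\times S^2$. We remove only some of the symmetries, and leave a group made of pure braid groups and torus twists. The manifold is built so that one braid acts on many tangles at once, and it is standard if some braid undoes all of these tangles. A halting computation provides such a braid. Conversely, the link surgery formula of Fintushel and Stern \cite{fs} turns a diffeomorphism into a solution of some linear equations over $\Z[x^{\pm1},y^{\pm1}]$, and a solution exists only if the machine halts.

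Gompf \cite{g2} used the Fintushel--Stern formula to detect boundary twists of infinite order. Simulating register machines in modules over group rings of abelian groups goes back to Kharlampovich \cite{kh}.

\section{Background}\label{background}

To \emph{blow up} is to take the connected sum with $\bCP$. A $2$-handle has framing $k$ with respect to a normal vector field along its attaching circle if the relative Euler number of its core is $k$. Blowing up a point of the core lowers $k$ by one. We write $\doteq$ for equality of Laurent polynomials up to units, and $\tau_c$ for the Dehn twist about a curve $c$.

For a free group $F$, an (abelianized) Fox derivative $\partial:F\to\Z[F/F']$ satisfies $\partial(ab)=\partial a+[a]\,\partial b$. Hence
\begin{equation}\label{fox}
\partial(w\mu w^{-1})=(1-[\mu])\,\partial w+[w]\,\partial\mu .
\end{equation}
By Magnus's theorem, an element lies in the second commutator subgroup $F''$ exactly when its derivatives with respect to a basis all vanish.

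Let $L\subset S^3$ be a link with at least two components, with exterior $E_L$, meridians $m_j$ and Alexander polynomial $\Delta_L$. Remove a neighborhood of a regular fiber from the elliptic surface $E(N_j)$, $N_j\ge1$, and glue the rest to the $j$-th boundary component of $S^1\times E_L$, taking fibers to the tori $S^1\times m_j$. Doing this for all $j$ gives a closed oriented simply connected manifold $V_L$.

\begin{Thm}[{\cite[Corollary 1.10]{fs}}]\label{FS}
With $t_j=\exp(2[S^1\times m_j])$, the Seiberg--Witten invariant of $V_L$ is $\Delta_L(t_1,t_2,\dots)\prod_j(t_j^{1/2}-t_j^{-1/2})^{N_j-1}$.
\end{Thm}

A particular gluing is used in \cite{fs}. The others differ from it by fiber preserving diffeomorphisms, which extend over the elliptic pieces \cite[\S8.3]{gs}. The classes $[S^1\times m_j]$ are linearly independent. Indeed, a properly embedded surface in $pt\times E_L$ dual to $m_i$ can be capped off in the elliptic pieces, which are simply connected, and it meets $S^1\times m_j$ algebraically $\delta_{ij}$ times.

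\begin{Thm}[{\cite[Theorem 0.7, Proposition 0.8]{bo}}]\label{Boyer}
Let $B$ be a compact simply connected $4$-manifold with connected boundary and odd intersection form. Every diffeomorphism of $\partial B$ which acts trivially on $H_*(\partial B)$ extends to a homeomorphism of $B$.
\end{Thm}

\begin{Def}
Let $M$ be a $3$-manifold, and orient $S^1\times M$. A \emph{fiber handle} is a $2$-handle attached along a circle $S^1\times pt\subset S^1\times\partial M$, with framing $-1$ with respect to the product framing.
\end{Def}

The next lemma is a form of the fishtail trick \cite[Lemma 2.2]{g1}.

\begin{Lem}\label{fishtail}
Let $M$ be a $3$-dimensional handlebody, and let $C$ be $S^1\times M$ with one fiber handle. Let $f:\partial M\to S^1$ equal $1$ near the attaching point. Then the map $(\zeta,z)\mapsto(f(z)\zeta,z)$, extended by the identity to $\partial C$, extends to a diffeomorphism of $C$.
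\end{Lem}

\begin{proof}
The circle action extends over the handle as the Hopf action, with one fixed point, and the orbit space is again $M$. Remove an invariant ball about the fixed point. What remains is a principal circle bundle over $M_0=M-\operatorname{int}B^3$, with Euler number $\pm1$ on $\partial B^3$. Put $f=1$ on $\partial B^3$, and let $\psi$ be a diffeomorphism of $M_0$ which is the identity near the boundary. The only obstruction to extending $f$ to a bundle map covering $\psi$ lies in the free abelian group $H^2(M_0,\partial M_0)=H_1(M)$. If $\psi$ drags $B^3$ around a loop $c$, it takes a relative $2$-cycle $\Phi$ to $\Phi\pm(\Phi\cdot c)\,\partial B^3$. So the obstruction for $\psi$ differs from the one for the identity by $\pm[c]$. Choose $c$ to make it vanish, and extend by the identity over the ball.
\end{proof}

A tangle is \emph{trivial} if, as a pair, it is diffeomorphic to $(D^2,\text{finite set})\times[0,1]$. Its exterior is a handlebody.

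\begin{Lem}\label{tangles}
Let $T_1,T_2$ be trivial tangles with $k\ge2$ strands in a ball in $S^3$, joining the same pairs of endpoints. Let $M_1,M_2$ be their exteriors, and $Q$ the punctured boundary sphere of the ball. There is a tangle $W$ in the complementary ball, with one closed component, which has the following property. If $\Delta_{T_1\cup W}\doteq\Delta_{T_2\cup W}$, with the variables matched along $W$, then every loop in $Q$ which is null-homotopic in $M_1$ lies in $\pi_1(M_2)''$.
\end{Lem}

\begin{proof}
Identify the ball with $D^2\times[0,1]$ so that $T_1$ is vertical. Then $T_2$ is a pure string link. Let $W$ consist of the arcs of the braid closure together with the braid axis. The exterior $E_i$ of $T_i\cup W$ is $M_i$ with its bottom and top identified. Call these two punctured disks $P_0$ and $P_1$.

Choose algebraically independent numbers $t_j=e^{2\pi ia_j}$ with $0<a_j<1/(k+1)$. Let $\C_t$ be the local system with holonomy $t_j$ around the $j$-th strand. By \cite[Lemma 2.1, Theorem 3.4 and its proof]{klw}, restriction from $H^1(M_i;\C_t)$ to either punctured disk is an isomorphism, and the resulting Gassner map
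$$A_i:H^1(P_0;\C_t)\to H^1(P_1;\C_t)=H^1(P_0;\C_t)$$
preserves a definite Hermitian form. Of course $A_1=\id$.

Give the meridian of the axis the holonomy $s\in\C^*$. By the Mayer--Vietoris sequence, $H^1(E_i;\C_{t,s})\cong\ker(A_i-s)$. A nontrivial character of a link group has nonzero $H^1$ exactly when it is a zero of the Alexander polynomial. (With at least two components, the first elementary ideal is the product of the polynomial and the augmentation ideal; see \cite{h}.) So the hypothesis says that $A_1$ and $A_2$ have the same eigenvalues. Since $A_2$ is unitary, $A_2=\id$.

As $t_1\cdots t_k\ne1$, we have $H^1(Q;\C_t)=H^1(P_0;\C_t)\oplus H^1(P_1;\C_t)$, and both $H^1(M_i;\C_t)$ restrict onto the diagonal. Hence every $\C_t$-valued cocycle on $\pi_1(M_2)$ agrees on $\pi_1(Q)$ with a cocycle on $\pi_1(M_1)$. It therefore vanishes on any loop $c\subset Q$ which is null-homotopic in $M_1$. In particular the Fox derivatives of $c$ in the free group $\pi_1(M_2)$ vanish at $t$. By algebraic independence they are zero.
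\end{proof}

\begin{Lem}\label{handles}
Let $B$ be a compact simply connected $4$-manifold with nonempty connected boundary.
\begin{enumerate}
\item[(a)] If a handle decomposition of $B$ has $k$ handles of index $3$ and none of index $4$, then the union of its other handles is $B\natural k(S^2\times D^2)$.
\item[(b)] For some $k\geq 0$ and $l\ge1$, the manifold $B\natural k(S^2\times D^2)\#l\,\bCP$ is a trace.
\end{enumerate}
\end{Lem}

\begin{proof}
Homotopic arcs in a $4$-manifold are isotopic, so the cocores of the $3$-handles are trivial arcs. Removing them gives (a).

For (b) we may now assume that $B$ has one $0$-handle and no handles of index above $2$. For each $1$-handle add a $2$-handle along a $0$-framed unknot. Since $\pi_1(B)=1$, we can slide it over the old $2$-handles until its attaching circle is homotopic, in the boundary of the $1$-handlebody, to a circle which cancels that $1$-handle. The homotopy consists of isotopies and crossing changes, and each crossing change among the new circles can be made by sliding over a new $(-1)$-framed unknot. Then all $1$-handles cancel.
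\end{proof}

The following is a partial version of the rigidification in \cite{ar,ay}. We use Dehn surgery in place of their invertible cobordisms.

\begin{Lem}\label{rigid}
Let $Y_0$ be a closed connected oriented $3$-manifold. Fix a nonempty finite family of disjoint submanifolds $S^1\times\Sigma_i\subset Y_0$, called \emph{gates}, where the $\Sigma_i$ are compact connected planar surfaces of negative Euler characteristic. There is a cobordism from $Y_0$ to a manifold $Y$, consisting of $2$-handles attached away from the gates, such that:
\begin{enumerate}
\item[(a)] it embeds in a blow-up of $Y_0\times[0,1]$, extending the identity of $Y_0\times0$;
\item[(b)] the gate diffeomorphisms represent a subgroup of finite index in $\pi_0\Diff(Y)$.
\end{enumerate}
Here a \emph{gate diffeomorphism} is the identity outside the gates, and on $S^1\times\Sigma_i$ it has the form $(\zeta,z)\mapsto(f_i(z)\zeta,\beta_i(z))$, with $f_i=1$ and $\beta_i=\id$ near $\partial\Sigma_i$.
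\end{Lem}

\begin{proof}
By Myers \cite{my} and Thurston \cite{th}, each component of the complement of the gates contains a null-homotopic knot with hyperbolic exterior, and all but finitely many surgeries on this knot are hyperbolic. The knot bounds an immersed disk in the product of that component with $[0,1]$. Blowing up the double points, and then further points, makes the disk embedded with any sufficiently negative framing. Attach $2$-handles along the knots with such framings, chosen so that the surgeries are hyperbolic. This gives (a).

The gates and the hyperbolic pieces form the JSJ decomposition of $Y$, which every diffeomorphism preserves up to isotopy. The hyperbolic pieces have finite mapping class groups. So the diffeomorphisms supported in the gates represent a subgroup of finite index. A diffeomorphism of $S^1\times\Sigma_i$ fixing the boundary preserves the center of the fundamental group, so it is homotopic rel boundary to one of the stated form. By \cite[Theorem 7.1]{w} it is isotopic to it rel boundary.
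\end{proof}

Finally we put the halting problem in the form we need.

\begin{Def}
A \emph{network} is a finite directed graph $\Gamma$ with two distinct marked vertices $\vin,\vout$, in which each edge $j$ carries a \emph{shift} $s_j\in\Z^2$ and a \emph{test} $\Lambda_j\in\{\Z^2,\ \Z\times0,\ 0\times\Z\}$. It defines an infinite undirected graph $\widetilde\Gamma$ with vertices $(v,t)$, where $v$ is a vertex of $\Gamma$ and $t\in\Z^2$. For each edge $j$ from $v$ to $v'$ and each $t\in\Lambda_j$, there is an edge $(j,t)$ joining $(v,t)$ to $(v',t+s_j)$.
\end{Def}

\begin{Lem}\label{network}
For every recursively enumerable $S\subset\N$ there is a network, without loops and with all valences at most $3$, with the following properties. The vertices $\omega_n=(\vin,(6^n,0))$ lie in distinct components of $\widetilde\Gamma$, and the component of $\omega_n$ contains a vertex over $\vout$ if and only if $n\in S$.
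\end{Lem}

\begin{proof}
There is a register machine which, started with $n$ in its first register and $0$ in the others, halts exactly when $n\in S$ \cite{mi}. Following Minsky and Conway \cite{c}, record the registers as the exponents in an integer of the primes $2,5,7,\dots$, omitting $3$. An instruction at the state $\sigma$ which adds one to the register of the prime $p$ becomes the rule $(\sigma,k)\to(\sigma',pk)$. An instruction which subtracts one, and jumps if the register is empty, becomes the rules $(\sigma,pk)\to(\sigma',k)$ and $(\sigma,pk+b)\to(\sigma'',pk+b)$, $0<b<p$. Here $k$ ranges over $\Z$.

Each configuration has at most one successor, and those in the halting state have none. So two configurations are joined by a chain of rules, used in either direction, exactly when their forward orbits meet. Let $\vin$ and $\vout$ be the initial and halting states. Then $(\vin,6^n)$ is joined to the halting state exactly when $n\in S$. The exponent of $3$ never changes, so different inputs are not joined.

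Take the states as vertices. For each rule $(\sigma,ak+b)\to(\sigma',ck+d)$, add two vertices $u,u'$ and five edges:
$$
\begin{array}{c|ccccc}
\text{edge}&\sigma\to u&u\to u&u\to u'&u'\to u'&u'\to\sigma'\\ \hline
\text{test}&\Z\times0&\Z^2&0\times\Z&\Z^2&\Z\times0\\
\text{shift}&(-b,0)&(-a,1)&(0,0)&(c,-1)&(d,0)
\end{array}
$$
The loop at $u$ connects the points of each line $t_1+at_2=m$. Such a line is joined to $(\sigma,(m+b,0))$. It has one further connection exactly when $m=ak$, namely to the line $t_1+ct_2=ck$ over $u'$. Likewise the line $t_1+ct_2=m$ over $u'$ is joined to $(\sigma',(m+d,0))$. So these edges connect $(\sigma,(ak+b,0))$ with $(\sigma',(ck+d,0))$, and make no other connection between vertices over states.

To finish, subdivide the loops and split the vertices of high valence, using edges with test $\Z^2$ and shift $0$.
\end{proof}

\section{Proof of Theorem 3}\label{main}

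It is enough to treat sets $S$ containing $0$, and to allow $X_n\cong X$ for finitely many $n\notin S$. Indeed, given any $S$, apply this weaker statement to $\{0\}\cup\{2n+2:n\in S\}$ and take the sequence $X_{2n+2}$. Then replace its finitely many exceptional terms by a term of odd index which is not diffeomorphic to $X$.

\medskip\noindent{\bf Step 1. The manifolds $X(\g)$.}
Let $D\subset\C$ be the unit disk, with coordinate $z$. Let $R\subset(-1,1)$ be a finite set of at least two points, and $D_r$, $r\in R$, small disjoint round disks about them. For $I\subset R$ put $\Sigma_I=D-\bigcup_{r\in I}\operatorname{int}D_r$, and put $\Sigma=\Sigma_R$. Let $\Mod(\Sigma_I)$ be the mapping class group rel boundary. Its elements are always represented by maps equal to the identity near the boundary. Extension by the identity gives a surjection $\Mod(\Sigma)\to\Mod(\Sigma_I)$, written $g\mapsto g_I$.

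\begin{Def}
A \emph{box} is a subset $I\subset R$ with a family of disjoint arcs in $\operatorname{int}D$, each joining two points of $I$ and otherwise missing $I$. It determines a trivial tangle $T\subset D\times[0,1]$: push the interiors of the arcs down from the top $D\times1$, and take the segment $r\times[0,1]$ for each remaining $r\in I$. The exterior $M$ of $T$ meets the top in $\Sigma_I$.

A box without arcs is a \emph{product box}, and then $M=\Sigma_I\times[0,1]$. A product box may be given a \emph{window}, which is a disk with three holes $\Sigma'\subset\operatorname{int}\Sigma_I$, regarded as lying in the bottom of $M$.
\end{Def}

Let $H\subset\Mod(\Sigma)$ be the group of those $g$ for which some diffeomorphism of $M$ equals $g$ on $\Sigma\times1$ and the identity on the rest of $\partial M$. It contains every $g$ with $g_I=1$.

Fix finitely many boxes, indexed by $e$, with data $I_e,T_e,M_e,H_e$. Identify $S^1\times[0,1]$ with the annulus $\{1/2\le|\zeta|\le1\}$, so that the top is $|\zeta|=1$. Then $S^1\times M_e$ lies in $\C^2$, with coordinates $(z,\zeta)$, and we give it the complex orientation. Let $C_e$ be $S^1\times M_e$ with a fiber handle attached at a point of the bottom close to $\partial D$, outside the window.

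Let $Z$ be the unit disk in the $w$-plane, with disjoint open disks of radius $\epsilon$ removed about points $o_e$, one for each box. The \emph{hub} is $\Sigma\times Z\subset\C^2$ together with one fiber handle, attached along $pt\times\{|w|=\rho\}$, where $pt\in\partial D$ and $\rho$ is slightly less than $1$. Choose $\eta:\Sigma\to S^1$ equal to $(z-r)/|z-r|$ near each $\partial D_r$. For a tuple $\g=(g_e)$ in $\Mod(\Sigma)$, let $U(\g)$ be obtained by gluing every $C_e$ to the hub by the map
\begin{equation}\label{glue}
\iota_{g_e}(z,\zeta)=\bigl(g_ez,\ o_e+\epsilon\,\eta(g_ez)\,\zeta\bigr),\qquad z\in\Sigma,\ |\zeta|=1 .
\end{equation}
The factor $\eta$ is what keeps the Seiberg--Witten invariants in Step 2 from vanishing.

The boundary of $U(\g)$ is connected, and it is the same manifold for all $\g$, since $g_e=\id$ near $\partial\Sigma$. As gates we take the \emph{main gate} $\Sigma\times\{|w|=1\}$ and the products of the windows with $S^1$. Attach $2$-handles along an unlink of $0$- and $(-1)$-framed unknots, in a ball missing the gates. Their numbers will be fixed in Step 6. Then attach the cobordism of Lemma~\ref{rigid}. We make these attachments in the same way for all $\g$. Call the result $X(\g)$, and its boundary $Y$.

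\begin{Prop}\label{moves}
{\rm(a)} If $g'_e\in g_eH_e$ for all $e$, then $X(\g)\cong X(\g')$ rel boundary.

{\rm(b)} Let $\varphi$ be a gate diffeomorphism covering $\beta$ on $\Sigma$ and $\beta_e$ on the windows. Choose $k_e\in\Mod(\Sigma)$ with $(k_e)_{I_e}=\beta_e^{-1}$ if the box $e$ has a window, and put $k_e=1$ otherwise. Then $\varphi$ extends to a diffeomorphism $X(\g)\to X((\beta g_ek_e)_e)$.
\end{Prop}

\begin{proof}
It suffices to work with $U(\g)$. By (\ref{glue}), a diffeomorphism of $M_e$ which equals $h^{-1}$ on the top, times the identity of $S^1$, replaces $g_e$ by $g_eh$. This proves (a). If the box has a window, an isotopy in $\Sigma_{I_e}$ gives a diffeomorphism of $M_e$ equal to $\beta_e$ on the bottom, $k_e^{-1}$ on the top and the identity on the sides. It replaces $g_e$ by $g_ek_e$.

On the hub use $\beta\times\id$. We have
$$(\beta\times\id)\,\iota_g(z,\zeta)=\iota_{\beta g}(z,f(z)\zeta),\qquad f(z)=\eta(gz)/\eta(\beta gz),$$
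and $f=1$ near $\partial\Sigma$. By Lemma~\ref{fishtail}, $\beta\times\id$ extends over each $C_e$, by the identity on the rest of $\partial C_e$. This multiplies every entry of the tuple on the left by $\beta$.

It remains to realize the rotations $f_i$ of the circle factors of the gates. Apply Lemma~\ref{fishtail} to $C_e$ for a window, and to a collar of the main gate containing the fiber handle of the hub.
\end{proof}

\noindent{\bf Step 2. Detecting one box at a time.}
Let $Q_e$ be the punctured sphere $M_e\cap\partial(D\times[0,1])$. The group $\Mod(\Sigma)$ acts on it, by the identity outside $\Sigma\times 1$.

\begin{Prop}\label{detect}
Suppose that $X(\g)\cong X(\g')$ rel boundary, and that $T_e$ has at least two strands. If a loop in $Q_e$ is null-homotopic in $M_e$, then its image under $(g'_e)^{-1}g_e$ lies in $\pi_1(M_e)''$.
\end{Prop}

\begin{proof}
Extend $g\in\Mod(\Sigma)$ to a diffeomorphism of $D\times[0,1]$ which is $g$ on the top and the identity on the rest of the boundary. Gluing in $M_e$ by $g$ is the same as gluing in $gM_e$, the exterior of $gT_e$, by the identity. Prolong these tangles vertically through $D\times[1,2]$. Let $W$ be the tangle outside $D\times[0,2]$ which Lemma~\ref{tangles} gives for $g_eT_e$ and $g_e'T_e$. Put $L=g_eT_e\cup W$ and $L'=g'_eT_e\cup W$. By that lemma it suffices to prove $\Delta_L\doteq\Delta_{L'}$.

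We enlarge $X(\g)$ to a closed manifold in four stages. What is attached will be the same for $\g$ and $\g'$. We describe the results up to blow-ups.

(i) The handles added to $U(\g)$ embed in a blown-up collar of its boundary. Adding the rest of this collar brings us back to $U(\g)$.

(ii) Let $f\ne e$ be another box, and put $D^2=\{|\zeta|\le1\}$. Then $C_f$ embeds in a blow-up of $D\times D^2$, the core of its fiber handle being a disk $pt\times\{|\zeta|\le1/2\}$ blown up once. Enlarge $C_f$ to this manifold. Since $g_f\times\id$ is a diffeomorphism of $D\times D^2$, the result does not depend on $g_f$, and we take $g_f=1$. The part $\Sigma\times D^2$ fills one hole of the hub, and each $D_r\times D^2$ is a $2$-handle attached along $\partial D_r\times o_f$. Along this circle $\partial/\partial w$ is a positive multiple of $\overline{(z-r)}\,\partial/\partial\zeta$, by (\ref{glue}). So the handle has framing $-1$ with respect to $\partial/\partial w$. After this is done for all $f\neq e$, the surface $Z$ has become an annulus $\widehat Z$.

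(iii) For each $r\notin I_e$, attach a $2$-handle to $C_e$ along the solid torus $D_r\times\{|\zeta|=1\}$, with coordinates $z'=(z-r)\zeta$ and $\zeta'=1/\zeta$, $|\zeta'|\le1$. On the attaching circle $\partial/\partial z=\overline{\zeta'}\,\partial/\partial z'$, so this is a fiber handle. The meridians of the new solid torus in the boundary are the curves $(z-r)\zeta=\text{const}$, which by (\ref{glue}) are circles $\partial D_r\times w$. Hence the circles $\partial D_r\times o_f$, $f\ne e$, now form an unlink on which $\partial/\partial w$ is the zero framing. The handles attached along them in (ii) are therefore just blow-ups.

(iv) Identify $\widehat Z$ with $S^1\times[1,2]$, so that the circle coordinate $\theta$ is $(w-o_e)/\epsilon$ at height $1$, the circle $|w|=\rho$ is horizontal, and the points $o_f$ have distinct heights. The coordinate $\zeta=\theta/\eta(z)$ identifies $\Sigma\times\widehat Z$ with $S^1\times\Sigma\times[1,2]$, compatibly with (\ref{glue}). Our manifold is now $S^1\times M^+$, where $M^+=g_eM_e\cup(\Sigma\times[1,2])\subset E_L$, with two kinds of $2$-handles. Some are fiber handles. The others are attached along essential curves in distinct tori $S^1\times\partial D_r\times\text{height}$, $r\in I_e$, with framing $-1$ with respect to these tori.

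The region $O=E_L-M^+$ is connected and does not depend on $g_e$. Join the attaching points of the fiber handles to the boundary of a neighborhood of $W$ by disjoint arcs in $O$, and extend the cores by the annuli $S^1\times\text{arc}$. This places our manifold inside the union of $S^1\times E_L$ with $2$-handles, which are attached along essential curves in distinct tori $S^1\times\text{meridian}$, all with framing $-1$. Any sequence of essential simple curves $c_1,\dots,c_N$ on the torus occurs, in order, among the vanishing cycles of $E(N)$: use the relation $\prod(\tau_{c_i}\tau_{c_i'})^6=1$, where $c'_i$ meets $c_i$ once. The Lefschetz thimbles are disjoint disks with framing $-1$ outside a neighborhood of a fiber. So we can complete our manifold to $V_L$.

We have found a manifold $K$ such that $X(\g)\cup K$ and $X(\g')\cup K$ are blow-ups of $V_L$ and $V_{L'}$, with the same numbers $N_j$. The tori $S^1\times m_j$ can be chosen in $S^1\times O$, inside $K$. Extend the given diffeomorphism by the identity of $K$. It preserves the orientation and the independent classes $[S^1\times m_j]$. Consider the part of the Seiberg--Witten invariant carried by one coset of the span of these classes. By the blow-up formula it is zero or a monomial times the polynomial of Theorem~\ref{FS}, and the second case occurs for some coset. Therefore $\Delta_L\doteq\Delta_{L'}$.
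\end{proof}

\noindent{\bf Step 3. The boxes of a network.}
Let $\Gamma$ be the network of Lemma~\ref{network}. For each vertex $v$ choose points $p_v,p'_v<0$ and $q_v,q'_v>0$, all distinct. Let $R$ consist of these, a point $x$ to the left of them all, and a point $y$ to the right of them all.

Take $-i\in\partial D$ as base point. Let $\kappa_r$ be the straight segment from it to $D_r$, and $\mu_r$ the loop along $\kappa_r$ and around $D_r$. The $\mu_r$, $r\in I$, are a basis of $F_I=\pi_1(\Sigma_I)$. From now on we write $\Z^2$ multiplicatively, with generators also called $x$ and $y$. Let $\chi:F_R\to\Z^2$ send $\mu_x$ to $x$, $\mu_y$ to $y$, and the other generators to $1$. For a path $a$ in $D-\{x,y\}$ from $r$ to $s$, put $\chi(a)=\chi(\kappa_ra\kappa_s^{-1})$.

A \emph{pair} is $(p,q)$ with $p,q\in R$ and $x<p<0<q<y$. The points of each vertex form four pairs. Assign distinct ones to the ends of the edges at that vertex. Choose one further pair at $\vin$, the \emph{input pair}, and one at $\vout$, the \emph{output pair}. The pairs chosen are \emph{live}, and all other pairs are \emph{dead}. We use the following boxes. In (1) and (2) the arc $a$ runs from $p$ to $p'$ in the left half of $D$, and $b$ runs from $q$ to $q'$ in the right half.
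\begin{enumerate}
\item For each vertex, with points $p,p',q,q'$, the box $\{x,p,p',q,q',y\}$ with arcs $a,b$ such that $\chi(a)=\chi(b)=1$.
\item For each edge $j$, with initial pair $(p,q)$ and terminal pair $(p',q')$, the box $\{x,p,p',q,q',y\}$ with arcs $a,b$ such that $\chi(a)^{-1}\chi(b)=s_j$.
\item For each edge $j$ with $\Lambda_j\ne\Z^2$ and initial pair $(p,q)$, the product box $\{x,p,q,y\}$ with a window. The window is a round disk with holes about $x,p,q$ if $\Lambda_j=\langle x\rangle$, and about $p,q,y$ if $\Lambda_j=\langle y\rangle$.
\item For each dead pair, and for the input pair, the product box $\{x,p,q,y\}$ with no window.
\item The box with $I=\emptyset$.
\end{enumerate}
A pair $(p,q)$ assigned to an end of an edge lies in exactly two boxes with arcs, those of its vertex and its edge. Their sets meet exactly in $\{x,p,q,y\}$, because $\Gamma$ has no loops. The input and output pairs each lie in just one box with arcs.

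Let $\alpha$ be an embedded arc from $p$ to $q$ missing the other points of $R$. Write $\tau_\alpha$ for the twist about the boundary of a neighborhood of $D_p\cup\alpha\cup D_q$, and $\tau_r$ for the twist about $\partial D_r$. Put
$$A_\alpha=\tau_\alpha\tau_p^{-1}\tau_q^{-1}.$$
Then $(A_\alpha)_I=1$ unless $I$ contains both $p$ and $q$. We use the same notation for arcs missing only the other points of $I$, and then $A_\alpha\in\Mod(\Sigma_I)$.

Call $\alpha$ \emph{admissible} if it crosses the imaginary axis once. The twists about curves parallel to the boundaries of the two half disks multiply $\chi(\alpha)$ by $x^{\pm1}$ and $y^{\pm1}$. Up to isotopy fixing $\{x,p,q,y\}$, an admissible arc is determined by $\chi(\alpha)$, since the pure braid group on two strands is generated by the full twist.

Apply powers of the twist in the left half to a fixed admissible arc, to get admissible arcs $\alpha_n$ joining the input pair with $\chi(\alpha_n)=x^{6^n}$. Let $\g_n$ be the tuple with entry $A_{\alpha_n}$ at the input box and $1$ elsewhere. Define
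$$X=X(1,\dots,1),\qquad X_n=X(\g_n).$$

\noindent{\bf Step 4. If $n\in S$ then $X_n\cong X$.}
Consider a box with arcs $a,b$ as in (1) or (2). An admissible arc from $p$ or $p'$ to $q$ or $q'$ is \emph{clean} if its interior misses $a\cup b$. Extend it along $a$ and $b$ where necessary to a path from $p$ to $q$, and call $\chi$ of this path its \emph{weight}. The twists of the half disks show that each of the four pairs is joined by clean arcs of every weight. A \emph{token} of weight $t$ is a coset $A_\alpha^{\pm1}H$, where $\alpha$ is clean of weight $t$. It represents a clasp between the two bent strands of the tangle.

\begin{Lem}\label{slide}
A token of weight $t$ can be represented by a clean arc of weight $t$ joining any prescribed one of the four pairs.
\end{Lem}

\begin{proof}
By symmetry it suffices to move one end of a clean arc $\alpha$, running from $p$ to $q$, to $p'$. There are two clean arcs $\alpha',\alpha''$ from $p'$ to $q$ which run along the two sides of $a\cup\alpha$. They have the same weight as $\alpha$. Let $c$ bound a neighborhood of $a\cup\alpha$, and let $\tau_a$ be the twist about the curve surrounding $a$. With suitable labelling, the lantern relation gives
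$$A_\alpha A_{\alpha'}=A_{\alpha''}A_\alpha=\tau_a^{-1}\tau_c\tau_q^{-1}.$$
The curve surrounding $a$ bounds a disk in $M$. Capping off a pair of pants with this disk gives an annulus between $c$ and a parallel of $\partial D_q$. Twisting along the disk and the annulus shows that the right side lies in $H$. So $A_\alpha^{-1}H=A_{\alpha'}H$ and $A_\alpha H=A_{\alpha''}^{-1}H$.
\end{proof}

\begin{Lem}\label{lift}
Let $I_1\cap I_2=\{x,p,q,y\}$. For $i=1,2$ let $\gamma_i$ be an admissible arc from $p$ to $q$ missing the other points of $I_i$, and suppose $\chi(\gamma_1)=\chi(\gamma_2)$. Then some arc $\gamma$ from $p$ to $q$, missing the other points of $R$, is isotopic to $\gamma_i$ rel $I_i$ for both $i$.
\end{Lem}

\begin{proof}
Put $I_0=I_1\cap I_2$. Choose an arc $\gamma_0$, missing the other points of $R$, which is isotopic to both arcs rel $I_0$. Follow an ambient isotopy rel $I_0$ from $\gamma_0$ to $\gamma_i$ by one which fixes $\gamma_i\cup I_0$ and returns the points of $I_i-I_0$ to their places. This shows that $\gamma_i=\psi_i(\gamma_0)$, where $\psi_i$ pushes the points of $I_i-I_0$ along loops. By general position we may take the loops to miss the other points of $R$. Then $\psi_1$ is trivial rel $I_2$, and $\psi_2$ is trivial rel $I_1$. Take $\gamma=\psi_1\psi_2(\gamma_0)$.
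\end{proof}

Suppose a tuple has a token in a box $e_1$ and all other entries $1$. Let $(p,q)$ be a live pair shared by $e_1$ and another box with arcs $e_2$. By Lemma~\ref{slide}, write the token as $A_{\gamma_1}^{\delta}H_{e_1}$, with $\delta=\pm1$ and $\gamma_1$ running from $p$ to $q$. If $(p,q)$ is the initial pair of the edge $j$, assume that $\chi(\gamma_1)\in\Lambda_j$. Choose a clean arc $\gamma_2$ from $p$ to $q$ in the box $e_2$, with $\chi(\gamma_2)=\chi(\gamma_1)$. Take $\gamma$ from Lemma~\ref{lift}, and multiply the whole tuple on the left by $\beta=A_\gamma^{-\delta}$.

The entry of $e_1$ now lies in $H_{e_1}$, and the box $e_2$ has the token $A_{\gamma_2}^{-\delta}H_{e_2}$. The only other box which can contain both $p$ and $q$ is one of type (3). There $\beta_I$ is supported in the window, since $\chi(\gamma_1)\in\Lambda_j$. In all remaining boxes $\beta_I=1$. By Proposition~\ref{moves} we can reset every entry but that of $e_2$ to $1$. So we have passed the token from $e_1$ to $e_2$ without changing the diffeomorphism type.

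Let $j$ be an edge from $v$ to $v'$, and $t\in\Lambda_j$. A token of weight $t$ in the box of $v$ passes to one of weight $t$ in the box of $j$. A clean arc of that weight joining the terminal pair has $\chi=\chi(a)^{-1}t\chi(b)=s_jt$. So the token passes on to one of weight $s_jt$ in the box of $v'$. The same works in the opposite direction. Thus tokens move freely along $\widetilde\Gamma$.

Now start from $\g_n$. Choose a clean arc $\gamma$ in the box of $\vin$, joining the input pair, with $\chi(\gamma)=x^{6^n}$. Multiplication by $A_\gamma^{-1}$ clears the input box and creates a token at $\omega_n$. If $n\in S$, move this token to the box of $\vout$ and write it as $A_{\gamma'}^{\delta}H$, with $\gamma'$ joining the output pair. No other box contains this pair, so multiplication by $A_{\gamma'}^{-\delta}$ clears all boxes. Hence $X_n\cong X$.

\medskip\noindent{\bf Step 5. The converse.}

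\begin{Prop}\label{converse}
If $n\ne n'$ and some diffeomorphism $X_n\to X_{n'}$ restricts to a gate diffeomorphism of $Y$, then $n\in S$.
\end{Prop}

\begin{proof}
Write $\g_n=(g_e)$ and $\g_{n'}=(g'_e)$. Proposition~\ref{moves} gives $\beta$ and $k_e$ with $X((\beta g_ek_e)_e)\cong X(\g_{n'})$ rel boundary. We apply Proposition~\ref{detect} to each nonempty box.

For $\sigma\in\Mod(\Sigma)$ put $w_r(\sigma)=\sigma(\kappa_r)\kappa_r^{-1}$, so that $\sigma(\mu_r)=w_r(\sigma)\mu_rw_r(\sigma)^{-1}$. Let $d_s:F_R\to\Z[x^{\pm1},y^{\pm1}]$ be the Fox derivative with respect to $\mu_s$, followed by $\chi$. It factors through $F_I$ whenever $x,y,s\in I$. Write $w_r=w_r(\beta)$, and for each pair put
$$\ell_{pq}=d_q(w_p).$$
This is an equivariant linking number of two strands of the braid $\beta$.

\emph{Product boxes.} Let $I=\{x,p,q,y\}$. The top and bottom copies of $\mu_r$ are equal in $\pi_1(M)=F_I$. So Proposition~\ref{detect} says that $\beta$ and $\sigma=g'_ek_e^{-1}g_e^{-1}$ induce the same automorphism of $F_I/F_I''$. Differentiate the images of $\mu_r$ with respect to $\mu_s$, use (\ref{fox}), and cancel $1-[\mu_r]$. This gives
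$$d_s(w_r)=d_s(w_r(\sigma))\qquad\text{for distinct } r,s\in I.$$

For a dead pair $\sigma=1$, so $\ell_{pq}=0$. Every point other than $x,y$ belongs to a dead pair, so we also get
\begin{equation}\label{pins}
d_s(w_r)=0\qquad\text{if $r\ne s$ and one of $r,s$ is $x$ or $y$.}
\end{equation}

For a box of type (3), $\sigma_I$ is supported in the window, so in $F_I$ the element $w_p(\sigma)$ is a word in the three corresponding generators. Hence for every edge $j$, with initial pair $(p,q)$,
\begin{equation}\label{test}
\ell_{pq}\in\Z[\Lambda_j].
\end{equation}

For the input pair $\sigma=A_{\alpha_{n'}}A_{\alpha_n}^{-1}$. Once $D_p$ is filled in, $A_\alpha$ is isotopic to the identity by an isotopy which carries $p$ along $\alpha$, once around $q$, and back. So $A_\alpha$ acts trivially on $F_{\{x,q,y\}}$, and in this group $w_p(A_\alpha)$ is the conjugate of $\mu_q^{\pm1}$ by $\kappa_p\alpha\kappa_q^{-1}$. Using $w_p(\sigma_1\sigma_2)=\sigma_1(w_p(\sigma_2))\,w_p(\sigma_1)$, we find for the input pair that
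\begin{equation}\label{input}
\ell_{pq}=\pm x^{6^n}\pm x^{6^{n'}}.
\end{equation}

\emph{Boxes with arcs.} The vertical disk over the imaginary axis splits $\pi=\pi_1(M)$ as $\pi_L*\pi_R$, where each factor is free on meridians of its two strands. The curve surrounding $a$ gives the relation $\mu_pu\mu_{p'}u^{-1}=1$ in $\pi$, where $u$ is a word in $\mu_x,\mu_p,\mu_{p'}$ with $\chi(u)=\chi(a)$. By Proposition~\ref{detect}, $\beta$ takes this relator into $\pi''$. That is,
$$w_p\mu_pw_p^{-1}\equiv w'\mu_p(w')^{-1}\pmod{\pi''},\qquad w'=\beta(u)\,w_{p'}u^{-1}.$$
Let $\partial$ be the Fox derivative on $\pi$ with respect to the meridian of the strand from $q$ to $q'$. It vanishes on $\pi_L$. Applying it and cancelling $1-[\mu_p]$ gives $\partial w_p=\partial w'$.

Let $d$ be $\chi\circ\partial$, multiplied by a unit so that $d(\mu_q)=1$. The relation coming from $b$ gives $d(\mu_{q'})=-\chi(b)^{-1}$. So on $F_I$ we have
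$$d=d(\mu_y)\,d_y+d_q-\chi(b)^{-1}d_{q'} .$$
By (\ref{pins}), $d(w_x)=0$. Then (\ref{fox}) shows that $d$ vanishes on $\beta(\mu_x)$, $\beta(\mu_p)$ and $\beta(\mu_{p'})$, and hence on $\beta(u)$. Therefore $d(w_p)=d(w')=\chi(a)\,d(w_{p'})$. Using (\ref{pins}) once more, this reads
\begin{equation}\label{four}
\ell_{pq}-\chi(b)^{-1}\ell_{pq'}=\chi(a)\bigl(\ell_{p'q}-\chi(b)^{-1}\ell_{p'q'}\bigr).
\end{equation}

Now reduce modulo $2$. For an edge $j$ the pairs $(p,q')$ and $(p',q)$ are dead, so (\ref{four}) says that $\ell_{p'q'}=s_j\ell_{pq}$. For a vertex, (\ref{four}) says that the polynomials of its live pairs add up to zero. By (\ref{test}) we can form a finite mod $2$ chain in $\widetilde\Gamma$, in which the coefficient of the edge $(j,t)$ is the coefficient of $t$ in the polynomial of the initial pair of $j$. By these equations and (\ref{input}), its boundary is $\omega_n+\omega_{n'}$ plus a sum of vertices over $\vout$.

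The boundary of a finite chain has an even number of vertices in each component. The component of $\omega_n$ does not contain $\omega_{n'}$, so it contains a vertex over $\vout$. Thus $n\in S$.
\end{proof}

Suppose there were diffeomorphisms $\Phi_n:X_n\to X$ for infinitely many $n\notin S$. By Lemma~\ref{rigid}(b), two of their boundary restrictions lie in the same coset of the group of gate diffeomorphisms. Then for some $n\ne n'$ outside $S$, the map $\Phi_{n'}^{-1}\Phi_n$ restricts, after an isotopy, to a gate diffeomorphism. This contradicts Proposition~\ref{converse}. So $X_n\cong X$ for only finitely many $n\notin S$.

\medskip\noindent{\bf Step 6. The $X_n$ are homeomorphic traces.}
Let $B$ be the union of the hub and all $C_e$ except that of the input box, glued with $g_e=1$. It has connected boundary. Since $\pi_1(\Sigma)$ maps onto each $\pi_1(M_e)$, the group $\pi_1(B)$ is a quotient of $\pi_1(\Sigma)\times\pi_1(Z)$. The fiber handles kill all boundary circles of $Z$ but one, so they kill $\pi_1(Z)$. The empty box then kills $\pi_1(\Sigma)$. So $B$ is simply connected, and by Lemma~\ref{handles}(b) some $B^+=B\natural k(S^2\times D^2)\#l\,\bCP$ with $l\ge1$ is a trace.

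The input box is attached to $B$ by $2$-handles and by $k'=|R|-4$ handles of index $3$. In Step 1 we use $k+k'$ unknots with framing $0$ and $l$ unknots with framing $-1$. By Lemma~\ref{handles}(a), adding these to $U(\g_n)$ or to $U(1,\dots,1)$ gives a trace. The cobordism of Lemma~\ref{rigid} adds only $2$-handles. So $X$ and all $X_n$ are traces.

The elements $A_{\alpha_n}$ are conjugate, so $\sigma=A_{\alpha_n}A_{\alpha_0}^{-1}$ is a commutator. Since $\Sigma$ is planar, $\Mod(\Sigma)$ acts trivially on $H_1(\Sigma)$. Hence the variation $H_1(\Sigma,\partial\Sigma)\to H_1(\Sigma)$, $c\mapsto g(c)-c$, is additive in $g$, and it vanishes for $\sigma$. Consider the copy of $\Sigma\times S^1$ in $\partial B^+$ along which the input box is attached, parametrized by $\iota_1$. The map $\sigma\times\id$ on it, extended by the identity, acts trivially on $H_1(\partial B^+)$, and by duality on all homology. By Theorem~\ref{Boyer} it extends to a homeomorphism of $B^+$. Together with the identity on the remaining pieces, this gives a homeomorphism $X_0\to X_n$. As $0\in S$, Step 4 gives $X_0\cong X$.

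Finally, $X_n$ is obtained by cutting $X$ open along a fixed copy of $\Sigma\times S^1$ and regluing by an explicit word in two fixed diffeomorphisms. So a triangulation of $X_n$ can be computed from $n$. In dimension $4$, two triangulations describe diffeomorphic manifolds exactly when they have isomorphic subdivisions. A search through all framed links and all such isomorphisms therefore ends with a framed link whose trace is $X_n$. This proves Theorem~\ref{T3}. \qed

\subsection{Proof of Theorem 1}
Apply Theorem~\ref{T3} to a recursively enumerable set $S$ which is not recursive. An algorithm as in Theorem~\ref{T1}, run on the links of the $X_n$, would decide membership in $S$. \qed

\subsection{Proof of Theorem 2}
Keep the same $S$. Then $X_n$ is an exotic copy of $X$ exactly when $n\in\N-S$, and this set is not recursively enumerable. The set of $n$ with $J_k(X_n)\ne J_k(X)$ for some $k$ is a recursively enumerable subset of $\N-S$. So it is a proper subset, which gives (a).

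If $X_n\cong X$, an isomorphism of subdivisions is a proof of this in ZFC. So if ZFC is consistent, the set of $n$ for which it proves $X_n\not\cong X$ is again a recursively enumerable subset of $\N-S$. This gives (b). \qed

\begin{Rm}
The only invariants computed above are Alexander polynomials. They rule out the identifications of the boundaries one at a time, and the problem is undecidable because there are infinitely many identifications to try. So the phenomenon lies exactly in the gap between relative and absolute exoticness, and the argument says nothing about diffeomorphism rel boundary. Our manifolds have large $b_2$ and contain spheres of square $-1$. We do not know whether Theorem~\ref{T1} holds for contractible manifolds or for Stein manifolds, the setting of \cite{ay}.
\end{Rm}

\end{document}
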